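\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\la}[1]{\langle #1\rangle}

\title[KAM tori with polynomial decay]{Full dimensional KAM tori with polynomial decay for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the nonlinear Schr\"odinger equation
\[
\ii u_t-u_{xx}+V*u+\epsilon f(x)|u|^4u=0,\qquad x\in\T,
\]
with $f$ smooth. For every $S>3$ we construct linearly stable full dimensional invariant tori with actions $I_n\asymp|n|^{-S}$. They exist for almost every prescribed frequency once $\epsilon$ is small, and also for a set of prescribed potentials whose measure tends to one. For this equation, this answers a question of Kuksin in the whole range of finite energy. The slowest decay reached before was $\exp(-\ln^\sigma|n|)$ with $\sigma>2$. We also prove that $S=3$ is the threshold of perturbation theory: for $f=1$, $2<S<3$ and almost every frequency, no branch of such tori has a Taylor expansion to all orders in $\epsilon$.
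\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\ii u_t-u_{xx}+V*u+\epsilon f(x)|u|^4u=0,\qquad x\in\T=\mathbb R/2\pi\Z,
\end{equation}
where $f$ is real and smooth, and $V*$ multiplies the $n$-th Fourier coefficient by $V_n\in[-1,1]$. For $u=\sum q_ne^{\ii nx}$ it takes the form $\dot q_n=\ii\,\partial H/\partial\bar q_n$, with
\begin{equation}\label{ham}
H=N+\epsilon P,\qquad N=\sum_{n\in\Z}(n^2+V_n)|q_n|^2,\qquad P=\frac13\int_\T f|u|^6\,\frac{dx}{2\pi}.
\end{equation}
When $\epsilon=0$ all the actions $I_n=|q_n|^2$ are conserved, and a typical solution fills a torus of full dimension.

Finite dimensional invariant tori of such equations are well understood; see \cite{KP,K}. For the full dimensional ones, Kuksin \cite[Problem 7.1]{K} asked the following.

\vskip6pt
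{\it Do tori with $I_n\asymp|n|^{-S}$ survive the perturbation, for some $S>0$?}
\vskip6pt

The first almost periodic solutions, due to Bourgain \cite{B96} and P\"oschel \cite{P02}, have extremely fast decay. Bourgain \cite{B05} then treated all modes at once and obtained $I_n\asymp e^{-b|n|^{\theta}}$ with $\theta=1/2$ for $f=1$. Cong--Liu--Shi--Yuan \cite{CLSY} reached every $\theta\in(0,1)$. Cong--Mi--Shi--Wu \cite{CMSW} and Biasco--Massetti--Procesi \cite{BMP21} allowed the nonlinearity to depend on $x$. To our knowledge the slowest decay obtained so far is $I_n\asymp e^{-b\ln^\sigma|n|}$ with $\sigma>2$, by Cong \cite{C} for $f=1$ and by Wu \cite{W} for variable $f$. All these tori consist of $C^\infty$ functions. Solutions of finite regularity were constructed in \cite{BMP23}, on a sparse set of modes. For equations without potential, Bernier--Gr\'ebert--Robert \cite{BGR} and Bernier--Procesi \cite{BP} found infinite and full dimensional tori, with superexponentially decaying parameters.

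In the opposite direction, Tong--Li \cite{TL} recently constructed bounded potentials that satisfy Bourgain's Diophantine condition, but for which there is no invariant torus with actions uniformly close, in relative terms, to $|n|^{-S}$, for $S$ in an interval $(3,S_0)$. So the arithmetic condition used in the earlier works does not suffice for polynomial decay. We show that the answer to Kuksin's question for (\ref{nls}) is nevertheless positive for typical parameters.

We need two definitions. Throughout, $\la n=1+|n|$.

\begin{defn}
The amplitudes are $a_n=\la n^{-s}\varpi_n^{-1}$, where $s>1$, $\inf\varpi_n>0$ and $\varpi_{\pm n\pm n'}\le C\varpi_n\varpi_{n'}$. The main case is $\varpi\equiv1$. The space $\mathfrak H_a$ consists of the sequences with $\|q\|_a=\sup_n|q_n|/a_n<\infty$. We always assume that
\begin{equation}\label{f}
\sum_m|\widehat f(m)|\,\varpi_m\la m^D<\infty\qquad\text{for every }D.
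\end{equation}
\end{defn}

For $\varpi\equiv1$, condition (\ref{f}) says that $f\in C^\infty$. Since $s>1$, we have for all choices of signs
\begin{equation}\label{alg}
\sum_{n_2,\dots,n_6}|\widehat f(n_1\pm n_2\pm\dots\pm n_6)|\,a_{n_2}\cdots a_{n_6}\le Ca_{n_1},
\end{equation}
so the nonlinearity is bounded on $\mathfrak H_a$.

\begin{defn}
Let $\omega\in\ell^\infty(\Z;\mathbb R)$ and $\lambda_n=n^2+\omega_n$. A \emph{full dimensional torus with frequency $\omega$} is a bounded injective map $U:\T^\Z\to\mathfrak H_a$, whose components are continuous for the product topology, such that $t\mapsto U(\varphi+\lambda t)$ solves (\ref{nls}) for every $\varphi$. The unperturbed torus is $U^{(0)}_n(\varphi)=a_ne^{\ii\varphi_n}$.
\end{defn}

Let $\mathbb P$ be the product Lebesgue measure on $\Xi=[-\frac12,\frac12]^\Z$.

\begin{thm}\label{main}
Let $s>3/2$. There are $c,\epsilon_*>0$ such that the following holds for $0<\epsilon_0\le\epsilon_*$.
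\begin{itemize}
\item[(A)] There is a set $\mathcal G\subset\Xi$ with $\mathbb P(\mathcal G)\ge1-\epsilon_0^c$ such that, for all $\omega\in\mathcal G$ and $|\epsilon|<\epsilon_0$, equation (\ref{nls}) with a suitable $V$ has a full dimensional torus $U$ with frequency $\omega$. Both $V$ and $U$ are convergent power series in $\epsilon$, with values in $\ell^\infty$ and in the bounded maps $\T^\Z\to\mathfrak H_a$. At $\epsilon=0$ they equal $\omega$ and $U^{(0)}$.
\item[(B)] For each $|\epsilon|<\epsilon_0$ there is a set $\mathcal G_\epsilon\subset\Xi$ with $\mathbb P(\mathcal G_\epsilon)\ge1-\epsilon_0^c$ such that, for every $V\in\mathcal G_\epsilon$, equation (\ref{nls}) has a full dimensional torus $U$ with some frequency $\omega$.
\end{itemize}
In both cases:
\begin{itemize}
\item[(1)] $\sup_\varphi\|U(\varphi)-U^{(0)}(\varphi)\|_a\le\epsilon_0^c$, and in particular $\frac12a_n\le|q_n|\le2a_n$ on the torus;
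\item[(2)] $\|V-\omega\|_\infty\le\epsilon_0^c$, and the numbers $n^2+\omega_n$ are rationally independent;
\item[(3)] the torus is linearly stable: the solutions in $\mathfrak H_a$ of the equation linearized along any of its orbits satisfy $\|v(t)\|_a\le C\la t\|v(0)\|_a$.
\end{itemize}
\end{thm}

With $\varpi\equiv1$ we obtain $I_n\asymp\la n^{-S}$ for every $S=2s>3$. These are exactly the power laws of finite energy. The solutions are almost periodic in $H^1$, and they do not belong to $H^{s-1/2}$. Letting $\epsilon_0\to0$ in (A), we see that almost every frequency is admissible for all small $\epsilon$.

The second result shows that (A) fails below the energy space.

\begin{thm}\label{sharp}
Let $f\equiv1$, $\varpi\equiv1$ and $1<s<3/2$. Let $r\ge6$ be an integer with $(6-4s)r>8$. For almost every $\omega\in\Xi$ there is no family of potentials $V^\epsilon$ and full dimensional tori $U^\epsilon$ with frequency $\omega$ such that, as $\epsilon\to0$,
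\[
V^\epsilon=\omega+\sum_{i=1}^{r+1}\epsilon^iV^{(i)}+o(\epsilon^{r+1}),\qquad
U^\epsilon=U^{(0)}+\sum_{i=1}^{r+1}\epsilon^iU^{(i)}+o(\epsilon^{r+1})
\]
in $\ell^\infty$ and in the space of bounded maps $\T^\Z\to\mathfrak H_a$, respectively.
\end{thm}

\begin{rem}
Any weight whose logarithm is an eventually increasing and concave function of $|n|$ is allowed. Thus Theorem \ref{main} also covers $a_n=e^{-b\ln^\sigma\la n}$ for all $\sigma>1$, and $a_n=e^{-b|n|^\theta}$. In the latter case it suffices that $|\widehat f(m)|\le Ce^{-b'|m|^\theta}$ with $b'>b$, where \cite{CMSW} asks for $b'>2b$.
\end{rem}

\begin{rem}
Theorem \ref{main} concerns almost every frequency, whereas \cite{B05,CMSW,C} treat every Diophantine one. Theorem \ref{sharp} does not exclude tori that depend irregularly on $\epsilon$. We do not decide the endpoint $s=3/2$, and we do not treat the equation without potential.
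\end{rem}

The proof of Theorem \ref{main} uses no Diophantine condition. We measure vector fields by the $\ell^p$ quasi-norm of their Fourier coefficients, with $p<1/2$, and we reveal the parameters one scale at a time. When the scale passes from $\eta$ to $\eta_+$, a given harmonic is resonant with probability about $\eta_+/\eta$. The resonant terms are left in the perturbation. On most parameter cubes their norm has dropped by almost $(\eta_+/\eta)^{1/p}$, while the KAM step requires only $(\eta_+/\eta)^2$. All constants are independent of the dimension. The NLS does not have finite norm, but we show that its resonant normal form does when $s>3/2$. This estimate is an interpolation between two lattice point counts.

Several ingredients come from earlier work. The splitting of the Hamiltonian into $R_0+R_1+R_2$ and the special role of the two largest modes are as in \cite{B05,CMSW}. The treatment of frequencies as parameters follows \cite{P01}. A preliminary normal form that exploits dispersion appears in \cite{BGR}; we build ours with Deprit's recursion \cite{D}, and estimate it by divisor counting on trees, in the manner of \cite{B93,GKO}. Fractional moments of small divisors go back to Aizenman--Molchanov \cite{AM}, and are used for a single normal form step in \cite{TL}. The exponent $1/2$ reflects Chirikov's rule \cite{Ch} that the width of a resonance is the square root of its coefficient.

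\section{KAM Iteration}

\subsection{Notation and the norm of the Hamiltonian}
Until Section \ref{limit} we set $q_n=0$ for $n\notin\Lambda=[-K,K]\cap\Z$. \emph{No constant will depend on $K$.} We use the coordinates
\[
q_n=a_n\sqrt{1+y_n}\,e^{\ii\varphi_n},\qquad \bar q_n=a_n\sqrt{1+y_n}\,e^{-\ii\varphi_n}
\]
on the complex domains $D(\mu,\rho)=\{|\mathrm{Im}\,\varphi|_\infty<\mu,\ |y|_\infty<\rho\}$, with $\rho\le1/2$. The vector field $X_R$ of a Hamiltonian $R$ is
\[
\dot\varphi_n=a_n^{-2}\partial_{y_n}R,\qquad\dot y_n=-a_n^{-2}\partial_{\varphi_n}R.
\]
We write $\{R,F\}=\mathrm{ad}_FR$ for the derivative of $R$ along $X_F$, and we ignore additive constants in Hamiltonians. For $k\in\Z^\Lambda$ let $|k|=\sum|k_n|$.

\begin{defn}
Let $0<p<1$, and let $R$ be holomorphic in $(\varphi,y)$ and in some parameters. Expand $X_R=\sum_k(X_k^\varphi,X_k^y)e^{\ii k\cdot\varphi}$ and set
\[
|X_k|_\rho=\sup\max\big(|X_k^\varphi|_\infty,\ \rho^{-1}|X_k^y|_\infty\big),\qquad
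\|R\|_{\mu,\rho}=\Big(\sum_k|X_k|_\rho^p\,e^{p\mu|k|}\Big)^{1/p}.
\]
The supremum is over $|y|_\infty<\rho$ and over the parameters.
\end{defn}

The quantity $\|\cdot\|^p_{\mu,\rho}$ is subadditive, and $|X_R|_\infty\le\|R\|_{\mu,\rho}$ on $D(\mu,\rho)$. Split $R=R_0+R_1+R_2$, where $R_0$ is independent of $y$, $R_1$ is linear in $y$, and $R_2=O(|y|^2)$. Cauchy's estimate gives $\|R_i\|_{\mu,\rho}\le3\|R\|_{\mu,\rho}$. For $\rho'\le\rho$, homogeneity and the Schwarz lemma give
\begin{equation}\label{scal}
\|R_0\|_{\mu,\rho'}=\frac\rho{\rho'}\|R_0\|_{\mu,\rho},\qquad
\|R_1\|_{\mu,\rho'}=\|R_1\|_{\mu,\rho},\qquad
\|R_2\|_{\mu,\rho'}\le\frac{\rho'}\rho\|R_2\|_{\mu,\rho}.
\end{equation}

\begin{lem}[Poisson bracket]\label{lie}
There are $c_0,C>0$, depending only on $p$, with the following property. Let $0<\delta<\min(\mu,\frac12)$ and $\|F\|_{\mu,\rho}\le c_0\delta$. Then the time-one map $\Phi_F$ of $X_F$ sends $D(\mu-\delta,(1-\delta)\rho)$ into $D(\mu,\rho)$ and moves points by at most $\|F\|_{\mu,\rho}$. Moreover, if $|c_n|\le1/n!$, then
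\[
\Big\|\sum_{n\ge1}c_n\,\mathrm{ad}_F^nR\Big\|_{\mu-\delta,(1-\delta)\rho}\le C\delta^{-1}\|F\|_{\mu,\rho}\|R\|_{\mu,\rho}.
\]
\end{lem}

\begin{prop}[Preliminary normal form]\label{nf}
Let $s>3/2$. There is $p\in(0,\frac12)$ such that the following holds for small $\epsilon_0$. For complex $|\epsilon|<\epsilon_0$ and $|V|_\infty<1$ there is a symplectic map $\Phi^0$ on $D(1,\frac12)$ with $|\Phi^0-id|_\infty\le C|\epsilon|$ and
\[
H\circ\Phi^0=\sum_n(n^2+V_n)a_n^2y_n+Z,\qquad\|Z\|_{1,1/2}\le C\epsilon_0.
\]
The map is holomorphic in $(\varphi,y,V,\epsilon)$ and real for real arguments, and $Z=0$ when $\epsilon=0$.
\end{prop}

Both statements are proved in the Appendix. From now on $p$ is given by Proposition \ref{nf}. Since $p<1/2$, we can fix $\beta,\chi\in(0,1)$ such that
\begin{equation}\label{expo}
2+2\beta<(1-\chi)/p,\qquad\text{and we set}\quad\alpha=\beta/6.
\end{equation}

\subsection{The homological equation}\label{hom}
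We describe one step of the iteration. Let $Q\subset\mathbb R^\Lambda$ be a cube with center $\xi^Q$, whose side $\eta$ is a small power of $2$. Write $\mathcal C_b(Q)=\{\xi\in\mathbb C^\Lambda:|\xi-\xi^Q|_\infty<b\}$ and $t=\eta^{1+\beta}$. Consider a Hamiltonian
\begin{equation}\label{form}
N+R,\qquad N=\sum_n\lambda_n(\xi)a_n^2y_n,\qquad\lambda_n(\xi)=n^2+w_n(\xi),
\end{equation}
which is holomorphic on $D(\mu,\rho)\times\mathcal C_{2\eta}(Q)$ and real for real arguments. Assume that $\rho\ge0.4$, that $\|\partial_\xi w-I\|_{\ell^\infty\to\ell^\infty}\le\frac12$, and that
\begin{equation}\label{hyp}
\|R_0\|_{\mu,\rho}\le t^2,\qquad\|R_1\|_{\mu,\rho}\le t,\qquad\|R_2\|_{\mu,\rho}^p\le2.
\end{equation}

Let $\eta_+$ be the power of $2$ with $\frac12\eta^{1+\alpha}<\eta_+\le\eta^{1+\alpha}$, and divide $Q$ into cubes $Q'$ of side $\eta_+$. We call $k\ne0$ \emph{resonant on $Q'$} if
\[
|k\cdot\lambda(\xi^{Q'})|\le6\eta_+|k|.
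\]
If $k\neq0$ is not resonant, then $|k\cdot\lambda(\xi)|\ge\eta_+|k|$ on $\mathcal C_{3\eta_+}(Q')$. For $i=0,1$ write $R_i=[R_i]+R_i^{\rm res}+R_i^{\rm nr}$, according to whether the harmonic is zero, resonant or nonresonant. The homological equation is
\begin{equation}\label{homeq}
\{N,F\}+R_0^{\rm nr}+R_1^{\rm nr}=0.
\end{equation}
It is solved on $\mathcal C_{3\eta_+}(Q')$ by dividing the $k$-th Fourier coefficient by $\ii k\cdot\lambda(\xi)$.

\subsection{The size of the resonant terms}

\begin{lem}\label{meas}
Each $k\ne0$ is resonant on a proportion at most $28|k|\eta^\alpha$ of the cubes $Q'$. For $0<\delta<\mu$, all but a proportion $C\delta^{-1}\eta^{\alpha\chi}$ of the cubes satisfy
\begin{equation}\label{good}
\|R_i^{\rm res}\|_{\mu-\delta,\rho}\le\eta^{\alpha(1-\chi)/p}\|R_i\|_{\mu,\rho},\qquad i=0,1.
\end{equation}
\end{lem}

\begin{proof}
The cubes on which $k$ is resonant lie in $\{\xi\in Q:|k\cdot\lambda(\xi)|\le7\eta_+|k|\}$. The derivative of $k\cdot\lambda$ along the vector $(\mathrm{sign}\,k_n)_n$ is at least $|k|/2$. So a line with this velocity spends a time at most $28\eta_+$ in that set. These lines enter $Q$ through at most $|k|$ faces. Hence the set has relative volume at most $28|k|\eta_+/\eta$.

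Now take all suprema over $\mathcal C_{2\eta}(Q)$, so that the numbers $|X_k|_\rho$ do not depend on $Q'$. Since $|k|e^{-p\delta|k|}\le C/\delta$, the average of $\|R_i^{\rm res}\|^p_{\mu-\delta,\rho}$ over $Q'$ is at most $C\delta^{-1}\eta^\alpha\|R_i\|^p_{\mu,\rho}$. Markov's inequality gives (\ref{good}).
\end{proof}

\subsection{The new perturbation and the new normal form}\label{new}
Fix a cube $Q'$ satisfying (\ref{good}). By (\ref{homeq}),
\[
(N+R)\circ\Phi_F=N+[R_1]+R_+,\qquad R_+=R_0^{\rm res}+R_1^{\rm res}+R_2+G,
\]
where
\[
G=\sum_{n\ge1}\frac1{n!}\mathrm{ad}_F^nR-\sum_{n\ge1}\frac1{(n+1)!}\mathrm{ad}_F^n(R_0^{\rm nr}+R_1^{\rm nr}).
\]
The average $[R_0]$ is a constant and has been dropped. The other average is $[R_1]=\sum v_n(\xi)a_n^2y_n$, and Cauchy's estimate gives
\begin{equation}\label{shift}
|v|_\infty\le t\ \text{ on }\mathcal C_{2\eta}(Q),\qquad\|\partial_\xi v\|_{\ell^\infty\to\ell^\infty}\le\eta^\beta\ \text{ on }\mathcal C_\eta(Q).
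\end{equation}

We estimate $G$ at the two radii $\rho$ and $t$. By (\ref{scal}) and (\ref{hyp}),
\[
\|R\|_{\mu,\rho}\le C,\qquad\|R\|_{\mu,t}\le Ct,\qquad\|F\|_{\mu,\rho}+\|F\|_{\mu,t}\le Ct/\eta_+\le C\eta^{5\alpha}.
\]
Assume $\eta^{5\alpha}\ll\delta$, and put $\mu_+=\mu-\delta$ and $\rho_+=(1-\delta)\rho$. Lemma \ref{lie} gives
\[
\|G\|_{\mu_+,\rho_+}\le C\delta^{-1}\eta^{5\alpha},\qquad\|G\|_{\mu_+,(1-\delta)t}\le C\delta^{-1}\eta^{5\alpha}t.
\]
We use the first bound for $G_2$. We use the second, together with (\ref{scal}), for $G_0$ and $G_1$. In view of (\ref{good}) we obtain
\begin{align}
\|R_{i+}\|_{\mu_+,\rho_+}&\le C\delta^{-1}\big(\eta^{\alpha(1-\chi)/p}+\eta^{5\alpha}\big)t^{2-i},\qquad i=0,1,\label{new1}\\
\|R_{2+}\|^p_{\mu_+,\rho_+}&\le\|R_2\|^p_{\mu,\rho}+(C\delta^{-1}\eta^{5\alpha})^p.\label{new2}
\end{align}

\section{Iteration and Convergence}

\subsection{The iterative lemma}
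The parameters of the $j$-th step, $j\ge0$, are as follows:
\begin{itemize}
\item[] $\eta_0$ is a power of $2$ with $\eta_0^{2+2\beta}\asymp\epsilon_0$, such that $\|Z_i\|_{1,1/2}\le\eta_0^{2+2\beta}$ for $i=0,1,2$;
\item[] $\eta_{j+1}=(\eta_j)_+$ and $t_j=\eta_j^{1+\beta}$;
\item[] $\delta_j=\frac1{10}(j+1)^{-2}$;
\item[] $\mu_0=1$ and $\mu_{j+1}=\mu_j-\delta_j$, so that $\mu_j>0.8$;
\item[] $\rho_0=\frac12$ and $\rho_{j+1}=(1-\delta_j)\rho_j$, so that $\rho_j>0.4$.
\end{itemize}
For any fixed $b>0$, the sum $\sum_j\delta_j^{-1}\eta_j^b$ is $O(\eta_0^b)$. We also fix a list $k^{(0)},k^{(1)},\dots$ containing every nonzero finitely supported integer sequence, with $|k^{(j)}|\le j+1$.

We treat (A) and (B) together. In case (B), $\epsilon$ is fixed and real, and $\xi$ is the potential. In case (A), $\epsilon$ is an additional complex parameter in the disc $|\epsilon|<\epsilon_0$, and we keep $w(\xi)=\xi$ at every step. Then the resonances do not depend on $\epsilon$.

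We say that a Hamiltonian (\ref{form}) is \emph{of level $j$} on a cube of side $\eta_j$ if it satisfies the assumptions of Section \ref{hom} with $(\eta,\mu,\rho)=(\eta_j,\mu_j,\rho_j)$, and in addition
\[
\|R_2\|^p_{\mu_j,\rho_j}\le2-2^{-j},\qquad\|\partial_\xi w-I\|_{\ell^\infty\to\ell^\infty}\le\sum_{i<j}\eta_i^\beta.
\]

\begin{lem}\label{iter}
Let $\epsilon_0$ be small, and let $H_j$ be of level $j$ on $Q$. Then all but a proportion $C\delta_j^{-1}\eta_j^{\alpha\chi}$ of the subcubes $Q'$ of side $\eta_{j+1}$ have the following properties.
\begin{itemize}
\item[(i)] The vector $k^{(j)}$ is not resonant on $Q'$, if it is supported in $\Lambda$.
\item[(ii)] There are holomorphic maps $\psi_j:\mathcal C_{2\eta_{j+1}}(Q')\to\mathcal C_{3\eta_{j+1}}(Q')$ and $\Phi_j:D(\mu_{j+1},\rho_{j+1})\to D(\mu_j,\rho_j)$, the latter symplectic and depending on the parameter, such that
\[
H_{j+1}(\,\cdot\,;\xi)=H_j\big(\Phi_j(\,\cdot\,;\psi_j(\xi));\psi_j(\xi)\big)
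\]
is of level $j+1$ on $Q'$.
\item[(iii)] We have $|\Phi_j-id|_\infty\le C\eta_j^{5\alpha}$, $|\psi_j-id|_\infty\le t_j$ and $\mathrm{Lip}\,\psi_j\le1+2\eta_j^\beta$. In case (B), $\psi_j=id$, and $w$ changes by at most $t_j$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{meas} we may discard the cubes on which (i) or (\ref{good}) fails. On the others take $\Phi_j=\Phi_F$. We have $t_{j+1}^2\ge\frac1{16}t_j^2\eta_j^{\alpha(2+2\beta)}$. By (\ref{expo}), both exponents in (\ref{new1}) are larger than $\alpha(2+2\beta)$. So (\ref{new1}) and (\ref{new2}) give the required bounds on $R_+$.

The frequency map has become $w+v$. In case (B) we keep it, and (\ref{shift}) gives the bound on its derivative. In case (A) we define $\psi_j$ by $\psi_j(\xi)+v(\psi_j(\xi))=\xi$. Since $t_j<\eta_{j+1}$, the contraction principle and (\ref{shift}) give a solution with the stated properties. Substituting $\psi_j$ for the parameter does not increase any norm.
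\end{proof}

\subsection{Convergence}
Divide $[-\frac12,\frac12]^\Lambda$ into cubes of side $\eta_0$. By Proposition \ref{nf}, $H\circ\Phi^0$ with $V=\xi$ is of level $0$ on each of them. Apply Lemma \ref{iter} repeatedly, and let $\mathcal G^K\subset\Xi$ be the set of points whose projection lies in a nested sequence of retained cubes. Then $\mathbb P(\mathcal G^K)\ge1-C\eta_0^{\alpha\chi}$.

Fix $\xi\in\mathcal G^K$. By (iii) the limits $\xi_i=\lim_j\psi_i\circ\dots\circ\psi_j(\xi)$ exist. They satisfy $\xi_i=\psi_i(\xi_{i+1})$ and $|\xi_i-\xi|_\infty\le2t_i$. Set $V=\xi_0$, and evaluate $\Phi^0$ at $V$ and $\Phi_i$ at $\xi_i$. By (iii) and Cauchy's estimate, $\Phi^0\circ\Phi_0\circ\dots\circ\Phi_j$ converges on $D(\frac12,\frac14)$ to a symplectic map $\Psi$, and
\begin{equation}\label{final}
H\circ\Psi=\sum_n(n^2+\omega_n)a_n^2y_n+R_*,\qquad R_*=O(|y|^2),\qquad|X_{R_*}|_\infty\le C.
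\end{equation}
Here $\omega=\xi$ in case (A), and $V=\xi$ in case (B). For some $c'>0$ we have, on $D(\frac14,\frac18)$,
\begin{equation}\label{close}
|V-\omega|_\infty+|\Psi-id|_\infty+\|D\Psi-I\|_{\ell^\infty\to\ell^\infty}\le C\epsilon_0^{c'}.
\end{equation}
With $\lambda_n=n^2+\omega_n$, property (i) gives
\begin{equation}\label{indep}
|k^{(j)}\cdot\lambda|\ge(\eta_{j+1}-2t_j)|k^{(j)}|\ge\eta_{j+1}/2
\end{equation}
whenever $k^{(j)}$ is supported in $\Lambda$. In case (A) all these objects are holomorphic in $\epsilon$, and $\Psi=id$ and $V=\omega$ at $\epsilon=0$.

Thus $\Psi(\varphi,0)$ is an invariant torus of the truncated equation. Linearizing (\ref{final}) at $y=0$ gives $\dot{\tilde y}=0$ and $\dot{\tilde\varphi}=B(t)\tilde y$, with $\|B(t)\|_{\ell^\infty\to\ell^\infty}\le C$. Together with (\ref{close}), this gives the bound (3) for the truncated equation.

\subsection{Proof of Theorem \ref{main}}\label{limit}
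Let $\mathcal G$, or $\mathcal G_\epsilon$, be $\limsup_K\mathcal G^K$. Its measure is at least $1-C\eta_0^{\alpha\chi}$. Fix $\xi$ in this set, and consider those $K$ for which $\xi\in\mathcal G^K$.

Let $\mathcal J$ be the matrix of the form $\sum a_n^2\,dy_n\wedge d\varphi_n$. Since $\Psi=\Psi^K$ is symplectic, $D\Psi=\mathcal J^{-1}(D\Psi^{-1})^T\mathcal J$. By (\ref{close}), the two components of $\Psi^K$ with index $n$ therefore satisfy
\[
|\partial_{\varphi_m}\Psi^K_n|\le2a_m^2/a_n^2.
\]
As $\sum a_m^2<\infty$, the functions $\Psi^K_n(\varphi,0)-(\varphi_n,0)$ are equicontinuous on the compact space $\T^\Z$ for each $n$. Along a subsequence they converge uniformly, and $V^K$ and $\omega^K$ converge coordinatewise. In case (A) the convergence is also locally uniform in $\epsilon$, by Cauchy's estimate.

Let $U$ be the limit, written in the coordinates $q$. By (\ref{alg}) and dominated convergence, we can pass to the limit in the integral form of each coordinate equation. Hence $U(\varphi+\lambda t)$ solves (\ref{nls}). Properties (1) and (2) follow from (\ref{close}) and (\ref{indep}), for a suitable $c$. The map $U$ is injective, because $\arg U_n=\varphi_n+\Theta_n(\varphi)$ with $\Theta$ a contraction for the supremum distance. In case (A), $V_n$ and $U_n/a_n$ are uniformly bounded holomorphic functions of $\epsilon$, which gives the power series.

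Finally, by (\ref{alg}) and Gronwall's lemma, the linearized equation has a unique locally bounded solution in $\mathfrak H_a$ for given initial data. This solution is the coordinatewise limit of the truncated ones, and (3) follows.\qed

\section{Optimality of the exponent}

In this section we prove Theorem \ref{sharp}. Suppose that a family as in the statement exists. Constants may depend on $r$, on $s$ and, except in the probabilistic estimates, on the family. We may assume that the numbers $\lambda_n=n^2+\omega_n$ are rationally independent. For a finitely supported integer sequence $k$, its momentum is $\sum k_nn$ and its energy is $E(k)=\sum k_nn^2$. The unit vectors are denoted by $e_n$.

\subsection{The Taylor coefficients}
Let $\mathcal N_n(q)=\sum q_{n_1}q_{n_2}q_{n_3}\bar q_{n_4}\bar q_{n_5}$, where $n_1+n_2+n_3-n_4-n_5=n$. The Fourier coefficients of $U=U^\epsilon$ on $\T^\Z$ satisfy
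\begin{equation}\label{rec}
\big((l-e_n)\cdot\lambda\big)U_{n,l}=(V_n-\omega_n)U_{n,l}+\epsilon\,\mathcal N_n(U)_l.
\end{equation}
Compare powers of $\epsilon$. By induction, $U^{(i)}_{n,l}=0$ unless $|l|\le4i+1$, $\sum l_j=1$, and $l$ has momentum $n$.

For $l\ne e_n$, (\ref{rec}) expresses $U^{(i)}_{n,l}$ through coefficients of lower order. Iterating, we obtain a sum over rooted trees. A node is either quintic or the insertion of some $V^{(i')}_m$. The line leaving a node carries a nonzero \emph{harmonic} $h=l'-e_m$ and a factor $(h\cdot\lambda)^{-1}$. The leaves are coefficients $U^{(i')}_{j,e_j}=O(a_j)$ or their conjugates. All the sums used below converge absolutely, so Fej\'er summation justifies computing products by convolution.

The monomials of $\mathcal N_n$ with $\{n_1,n_2,n_3\}=\{n_4,n_5,n\}$ as multisets add up to $\Omega_n(I)q_n$, where
\[
\Omega_n(I)=6\Big(\sum I_j\Big)^2-3\sum I_j^2-6I_n\sum I_j+4I_n^2;
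\]
this formula also appears in \cite{TL}. The case $l=e_n$ of (\ref{rec}) gives $V_n^{(1)}=-\Omega_n(a^2)$.

\subsection{A family of resonances}

\begin{lem}\label{fam}
For large $L$ there is a set $\mathcal K_L$ of $\asymp L^{4r-1}$ pairwise linearly independent vectors, not depending on $\omega$, with the following properties. Each $k\in\mathcal K_L$ has $4r+2$ nonzero entries. They equal $\pm1$ and lie in $cL\le|n|\le CL^2$. The sum of the entries, the momentum and the energy of $k$ vanish. Moreover $\mathcal A_k:=\prod_{k_n\ne0}a_n\asymp L^{-4s(r+1)}$, and for some $n_1$ with $k_{n_1}=-1$,
\begin{equation}\label{low}
a_{n_1}|U^{(r)}_{n_1,e_{n_1}+k}|\ge c\,\mathcal A_kL^{-2(r-1)}|k\cdot\lambda|^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Fix signs $\sigma_1,\dots,\sigma_{4r}$, half of them positive. For $x\in\mathbb R^{4r}$ and a set $S$ of indices with $\sigma_S:=\sum_S\sigma_i=\pm1$, put
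\[
D_S(x)=\sigma_S\sum_{i\in S}\sigma_ix_i^2-\Big(\sum_{i\in S}\sigma_ix_i\Big)^2.
\]
Consider the trees with $r$ quintic nodes whose leaves are these $4r$ indices, together with one more positive leaf attached to the top node. Let $\mathcal R(x)$ be the sum over these trees of $\prod D_S(x)^{-1}$, where $S$ runs through the sets of leaves below the $r-1$ lower nodes. It is homogeneous of degree $-2(r-1)$.

We claim that $\mathcal R$ does not vanish identically on the hyperplane $\sum\sigma_ix_i=0$. Give $2r-1$ positive indices the value $1$ and the last one the value $3z-2r+1$. Give $2r-2$ negative indices the value $0$ and the last two the values $z$ and $2z$. Let $z\to\infty$, and let $|S|=2j+1\ge5$. If $S$ contains none of the three large entries, then $D_S=-j(j+1)$. Otherwise $|D_S|\to\infty$. Indeed, the coefficient of $z^2$ vanishes only if $S$ contains exactly one large entry and its sign is $\sigma_S$, and in that case the coefficient of $z$ is nonzero. So only the trees with the three large entries attached to the top node survive. They all have the sign $(-1)^{r-1}$, which proves the claim.

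Choose $x^*$ in the hyperplane such that $\mathcal R(x^*)\ne0$, all $D_S(x^*)$ with $|S|\ge5$ are nonzero, and $\sum\sigma_i(x_i^*)^2\ne0$. We also require that its entries be distinct and that $\sum_S\sigma_ix_i^*\ne0$ for each nonempty proper subset $S$. All these conditions are generic. There are $\asymp L^{4r-1}$ integer points $x$ with $\sum\sigma_ix_i=1$ and $x/L$ in a small fixed ball around $x^*$. For each of them $\sum\sigma_ix_i^2$ is odd, and we define
\[
2n_2+1=\sum\sigma_ix_i^2,\qquad n_1=n_2+1,\qquad k=\sum\sigma_ie_{x_i}+e_{n_2}-e_{n_1}.
\]
Then $|n_1|,|n_2|\asymp L^2$, and all assertions except (\ref{low}) are clear.

Since $|e_{n_1}+k|=4r+1$, the trees for $U^{(r)}_{n_1,e_{n_1}+k}$ have $r$ quintic nodes and the leaves $a_{x_i},a_{n_2}$. A lower divisor that does not involve the leaf $n_2$ equals $D_S(x)+O(1)$ and has size $\asymp L^2$. One that involves $n_2$ has size at least $cL^3$, because the $x_i$ in that subtree have total momentum of size $\asymp L$. Thus the left side of (\ref{low}) equals $\mathcal A_k|k\cdot\lambda|^{-1}L^{-2(r-1)}|\mathcal R(x/L)+O(1/L)|$.
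\end{proof}

For $k\in\mathcal K_L$, consider the vectors $h\ne0,\pm k$ of zero momentum that are the sum of a restriction of $k$ to part of its support and of at most three vectors $\pm e_j$. Let $\mathcal H_k$ be the set of those with $|E(h)|\le4r+5$. The others satisfy $|h\cdot\lambda|\ge1$. Cancelling equal and opposite unit vectors and applying Lemma \ref{three}, we get $\#\mathcal H_k\le CL^{1/2}$. No $h\in\mathcal H_k$ is proportional to $k$, since $|h|\le4r+5$.

\begin{lem}\label{bc}
For almost every $\omega$ there are arbitrarily large $L$ and vectors $k\in\mathcal K_L$ with
\begin{equation}\label{event}
|k\cdot\lambda|\le L^{-(4r-2)},\qquad|h\cdot\lambda|\ge L^{-1}\quad\text{for all }h\in\mathcal H_k.
\end{equation}
\end{lem}

\begin{proof}
If $k,h$ are linearly independent integer vectors, then
\[
\mathbb P(|k\cdot\lambda|\le b,\ |h\cdot\lambda|\le b')\le4bb'.
\]
For $k\in\mathcal K_L$ we have $k\cdot\lambda=k\cdot\omega$, which has a positive continuous density near $0$. Let $X_L$ count the $k\in\mathcal K_L$ satisfying the first condition in (\ref{event}). Let $Y_L$ count those among them that violate the second. Then
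\[
\mathbb EX_L\asymp L,\qquad\mathbb EX_L^2\le CL^2,\qquad\mathbb EY_L\le CL^{1/2}.
\]
By the Paley--Zygmund inequality, $\mathbb P(X_L\ge cL)\ge c$. Along a sufficiently lacunary sequence of $L$, the variables $X_L$ depend on disjoint sets of coordinates. The two Borel--Cantelli lemmas then show that, almost surely, $X_L\ge cL$ infinitely often and $Y_L<cL$ eventually.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
Take $L$ and $k$ as in Lemma \ref{bc}, and set
\[
J_m=a_m\big(U^{(r)}_{m,e_m+k}+\overline{U^{(r)}_{m,e_m-k}}\big).
\]
It vanishes unless $k_m\ne0$, and then only one of the two terms can be nonzero. Choose $n$ for which $|J_n|$ is largest. By (\ref{low}) and (\ref{event}),
\begin{equation}\label{Jn}
|J_n|\ge c\,\mathcal A_kL^{2r}.
\end{equation}
Replacing $k$ by $-k$ if necessary, we may assume $k_n=-1$. Put $l=e_n+k$, so that $|l|=4r+1$. We examine the right side of (\ref{rec}) at order $r+1$.

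Its trees have at most $4r+5$ leaves, namely those of $l$ and at most two cancelling pairs. So, up to sign, the harmonic of each lower line is a restriction of $k$ plus at most three vectors $\pm e_j$. Consider first the trees in which no lower line has harmonic $\pm k$. They have at most $r$ divisors, each of size at least $1/L$. Since $\sum a_j^2<\infty$, they contribute $O(L^r\mathcal A_k/a_n)$.

A lower line with harmonic $\pm k$ represents a coefficient $U^{(r)}_{m,e_m\pm k}$. It must be attached to the top node, and the rest of the tree has the lowest possible order. If that node is quintic, the harmonic of its own monomial is $0$ or $2k$, and $2k$ is too long. Hence these terms add up to
\[
\big(V_n^{(1)}+\Omega_n(a^2)\big)U^{(r)}_{n,l}+a_n\sum_m\partial_{I_m}\Omega_n(a^2)J_m.
\]
The first summand vanishes. With $M_0=\sum a_j^2\ge1$, the second equals
\[
a_n\Big[(12M_0-6a_n^2)\sum_mJ_m-6\sum_ma_m^2J_m+(8a_n^2-6M_0)J_n\Big].
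\]

The mass $\sum|U_m|^2$ is conserved, so its $k$-th Fourier coefficient vanishes. At order $r$ this says that $\sum J_m$ is a sum of products of coefficients of orders less than $r$. No line in their trees has harmonic $\pm k$, so $\sum J_m=O(L^r\mathcal A_k)$ as above. Also $a_m\to0$ on the support of $k$ as $L\to\infty$. Therefore
\[
|k\cdot\lambda|\,|U^{(r+1)}_{n,l}|\ge5a_n|J_n|-CL^r\mathcal A_k/a_n.
\]
Since $a_n^2\ge cL^{-4s}$ and $r>4s$, the last term is negligible by (\ref{Jn}). We conclude that
\[
|U^{(r+1)}_{n,l}|/a_n\ge c\,\mathcal A_kL^{2r}L^{4r-2}\ge cL^{(6-4s)r-4s-2}.
\]
The exponent is positive. This contradicts the boundedness of $U^{(r+1)}$ in $\mathfrak H_a$.\qed

\section{Appendix}

\subsection{Technical lemmas}
A \emph{leg} is an integer $n_i$ with a sign $\sigma_i=\pm1$. Two legs are \emph{paired} if they have equal integers and opposite signs. For a tuple $\bn$ of legs, write
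\[
m(\bn)=\sum\sigma_in_i,\qquad E(\bn)=\sum\sigma_in_i^2,\qquad k(\bn)=\sum\sigma_ie_{n_i}.
\]
Below, $\nu>0$ is an arbitrarily small exponent, on which constants may depend. We often use $\la{n+n'}\le\la n\la{n'}$.

\begin{lem}\label{three}
Fix the signs and two integers $d,e$. There are at most two unpaired couples of legs with $m=d$ and $E=e$. There are at most $C(\la d\la e)^\nu$ triples with $m=d$ and $E=e$ that contain no pair.
\end{lem}

\begin{proof}
The first claim is elementary. For the second, put $x=n_1-n_3$ and $y=n_2-n_3$. For the signs $(+,+,-)$ we have $d^2-e=2xy\ne0$. For $(+,+,+)$ we have $3e-d^2=2(x^2-xy+y^2)$. The divisor bounds in $\Z$ and in $\Z[e^{2\pi\ii/3}]$ apply, and $x,y,d$ determine the triple. The other cases follow by symmetry.
\end{proof}

\begin{lem}\label{vertex}
Let $\tau>1/2$ and $u_n=\la n^{-\tau}$. For all signs and all integers $n_1,m,E$,
\[
\sum_{\substack{n_2,\dots,n_6\\ m(\bn)=m,\ E(\bn)=E}}u_{n_2}\cdots u_{n_6}\le C\la m^{\tau+1}\la E^\nu u_{n_1}.
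\]
\end{lem}

\begin{proof}
We prove the same bound for $\ell=2,4,6$ legs, by induction. For $\ell=2$ it follows from the momentum constraint. A pair among the legs $2,\dots,\ell$ can be summed, since $\sum u_n^2<\infty$, and this lowers $\ell$ by two. So assume there is no such pair, and order the legs so that $|n_2|\ge\dots\ge|n_\ell|$. The momentum constraint gives $u_{n_2}\le C\la m^\tau u_{n_1}$. It remains to bound $\sum u_{n_3}\cdots u_{n_\ell}$ by $C(\la m\la E)^\nu$.

Suppose that legs $1$ and $2$ are paired. If $\ell=4$, there are at most two terms. If $\ell=6$, fix $n_6$. By Lemma \ref{three} there are at most $C(\la m\la E\la{n_6})^\nu$ terms, each at most $u_{n_6}^4$. This is summable in $n_6$.

Suppose that they are not paired. Then
\[
|n_1|\le|\sigma_1n_1+\sigma_2n_2|+|\sigma_1n_1^2+\sigma_2n_2^2|\le|m|+|E|+8\la{n_3}^2.
\]
If $\ell=6$, fix $n_5$ and $n_6$. By Lemma \ref{three} and the last inequality, the number of triples $(n_2,n_3,n_4)$ is at most $C(\la m\la E\la{n_3})^\nu$, where $n_3$ may be taken from any one of them. This settles $\ell=4$. For $\ell=6$ we use $\la{n_3}^\nu u_{n_3}u_{n_4}\le\la{n_5}^\nu u_{n_5}u_{n_6}$, and are left with the convergent sum $\sum\la{n_5}^\nu u_{n_5}^2u_{n_6}^2$.
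\end{proof}

\subsection{Proof of Lemma \ref{lie}}
The vector field of a Poisson bracket is, up to sign, the commutator of the vector fields. By Cauchy's estimate, the commutator of $X_ke^{\ii k\cdot\varphi}$ and $Y_le^{\ii l\cdot\varphi}$ has the form $B_{kl}e^{\ii(k+l)\cdot\varphi}$ with
\[
|B_{kl}|_{(1-\delta)\rho}\le C(|k|+|l|+\delta^{-1})|X_k|_\rho|Y_l|_\rho.
\]
Take $p$-th powers and sum over $k$ and $l$. This gives
\[
\|\{R,F\}\|_{\mu-\delta,(1-\delta)\rho}\le C\delta^{-1}\|R\|_{\mu,\rho}\|F\|_{\mu,\rho}.
\]
Applying it $n$ times with $\delta/n$ in place of $\delta$, we get
\[
\frac1{n!}\|\mathrm{ad}_F^nR\|_{\mu-\delta,(1-\delta)\rho}\le\frac{n^n}{n!}\big(C\delta^{-1}\|F\|_{\mu,\rho}\big)^n\|R\|_{\mu,\rho}.
\]
Since $n^n\le e^nn!$, the $p$-th powers are bounded by a convergent geometric series. The claims about $\Phi_F$ follow from $|X_F^\varphi|_\infty\le\|F\|_{\mu,\rho}$ and $|X_F^y|_\infty\le\rho\|F\|_{\mu,\rho}$.\qed

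\subsection{Proof of Proposition \ref{nf}}
Because $s/2>3/4$, we can fix $p<1/2$, $\kappa>1$ and $\delta>0$ such that
\begin{equation}\label{choice}
sp\ge(1-\vartheta)(1+3\delta)+\vartheta\tau,\qquad\text{where}\quad\tau=\tfrac12+\delta,\quad\vartheta=p/\kappa<\tfrac12.
\end{equation}
Fix $A\ge2$ so large that $\gamma=1-1/A$ satisfies $\gamma\kappa>1$. Put $u_n=\la n^{-\tau}$. For a tuple $\bn$, let $q^{\bn}$ be the monomial with a factor $q_{n_i}$ for each positive leg and $\bar q_{n_i}$ for each negative leg.

\medskip
\noindent\textbf{Step 1. Trees.}
A \emph{tree of order $r$} has $r$ vertices, each with three positive and three negative half-edges. It has $r-1$ edges, each joining half-edges of opposite signs. The remaining $\ell=4r+2$ half-edges are the leaves, and we number them with the positive ones first. A \emph{labeling} assigns an integer to every edge and every leaf. The six legs at a vertex $v$ then have a momentum $m_v$ and an energy $E_v$. The leaves form a tuple $\bn$ with $m(\bn)=\sum m_v$ and $E(\bn)=\sum E_v$. A labeling is determined by $\bn$ and the numbers $m_v$.

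Each tree also carries a \emph{hierarchy}. This is an auxiliary parent--child relation on its vertices, with a single root $v_0$. Let $\mathcal E_v$ be the sum of $E_{v'}$ over $v$ and all its descendants. Then $\mathcal E_{v_0}=E(\bn)$, and $E_v$ is $\mathcal E_v$ minus the sum of $\mathcal E_{v'}$ over the children of $v$. So the numbers $\mathcal E_v$ determine the numbers $E_v$, and
\begin{equation}\label{EE}
\prod_v\la{E_v}\le\prod_v\la{\mathcal E_v}^2.
\end{equation}

For a polynomial $B$ of degree $4r+2$, we write $[B]\le b$ if $B$ is a sum, over trees $T$ of order $r$ and their labelings in $\Lambda$, of monomials $q^{\bn}$ whose coefficients are holomorphic in $|V|_\infty<1$ and bounded by
\[
c_T\prod_v|\widehat f(m_v)|\prod_{v\ne v_0}\la{\mathcal E_v}^{-\gamma},\qquad\text{with}\quad\sum_Tc_T\le b.
\]
We write $[B]^*\le b$ if this holds with the additional factor $\la{\mathcal E_{v_0}}^{-\gamma}$. We also use these symbols for the best such bounds. In particular $[P]\le1$.

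A Poisson bracket $\{B,W\}$ joins a leaf of a tree of $B$ to a leaf of a tree of $W$. Declare the root of the second tree to be a child of the root of the first. This shows that
\begin{equation}\label{br}
[\{B,W\}]\le\deg B\,\deg W\,[B]\,[W]^*.
\end{equation}

Let $\Pi$ keep the monomials of degree $\ell$ with $|E(\bn)|\le\ell^A$. For the other monomials,
\[
\Big|\sum\sigma_i(n_i^2+V_{n_i})\Big|\ge|E|-\ell\ge\tfrac12\la E\ge\tfrac12\ell\la E^\gamma.
\]
Hence, if $B$ has degree $\ell$, the equation $\{N,W\}=\Pi B-B$ has a solution with $[W]^*\le2[B]/\ell$.

\medskip
\noindent\textbf{Step 2. The transformation.}
Starting from $P_1=P$, define polynomials of degree $4r+2$ by
\begin{gather*}
(r-1)P_r=\sum_{i=1}^{r-1}\{P_i,W_{r-i}\}\quad(r\ge2),\qquad B_r=P_r+\sum_{i=1}^{r-1}\{Z_i,W_{r-i}\},\\
rZ_r=\Pi B_r,\qquad\{N,W_r\}=\Pi B_r-B_r.
\end{gather*}
Let $b_r=\max([P_r],[B_r])$. By (\ref{br}) and $4i+2\le6i$, we have $b_r\le24\sum_{i=1}^{r-1}b_ib_{r-i}$. Comparison with the Catalan numbers gives $b_r\le96^{r-1}$.

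To bound a component of $X_{W_r}$, hang the tree from the differentiated leaf and apply (\ref{alg}) at each vertex. This gives $\|X_{W_r}\|_a\le C^r$ on the complex ball $\|q\|_a,\|\bar q\|_a\le8$. So $W=\sum\epsilon^{r-1}W_r$ converges there for small $\epsilon$. Let $\Phi^0$ be the inverse of the time-$\epsilon$ map of the non-autonomous field $-X_W$. It is symplectic and holomorphic, and $\|\Phi^0-id\|_a\le C|\epsilon|$ on the ball of radius $4$. That ball contains $D(1,\frac12)$, on which $|q_n|,|\bar q_n|\asymp a_n$. So $|\Phi^0-id|_\infty\le C|\epsilon|$ in the coordinates $(\varphi,y)$.

For $B$ independent of $\epsilon$ we have $\partial_\epsilon(B\circ\Phi^0)=\{B\circ\Phi^0,W\}$. Therefore $\partial_\epsilon(H\circ\Phi^0)=P\circ\Phi^0+\{H\circ\Phi^0,W\}$. Comparing powers of $\epsilon$ with the recursion, we find
\[
P\circ\Phi^0=\sum\epsilon^{r-1}P_r,\qquad H\circ\Phi^0=N+\sum\epsilon^rZ_r.
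\]
The harmonics of $Z_r$ satisfy $|k|\le4r+2$. So the proposition will follow from
\begin{equation}\label{goal}
\sum_k|X_{Z_r,k}|_{1/2}^p\le C^r.
\end{equation}
From now on $r$ is fixed, and powers of $\ell=4r+2$ are absorbed in $C^r$.

\medskip
\noindent\textbf{Step 3. Reduction to two sums.}
Let $h(\bn)$ be the supremum over $V$ of the modulus of the total coefficient of the ordered tuple $\bn$ in $Z_r$. It vanishes unless $|E(\bn)|\le\ell^A$. The tuple contributes only to the harmonic $k(\bn)$, and only to the components whose index $n$ occurs in $\bn$. With $m=m(\bn)$, its contribution is at most
\[
C^rh(\bn)\,a_n^{-2}\prod_ia_{n_i}\le C^rh(\bn)\,\varpi_m\la n^{2s}\prod_i\la{n_i}^{-s}.
\]

Split the legs of $\bn$ into pairs and a \emph{reduced part} that contains no pair. If $n$ occurs in one of the pairs, mark the two legs of that pair. Otherwise mark the two largest legs $n',n''$ of the reduced part; then $\la n\le\la{n'}\le\ell\la m\la{n''}$. In both cases the contribution is at most
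\[
C^rh(\bn)\,\varpi_m\la m^s\prod_{i\text{ unmarked}}\la{n_i}^{-s}.
\]
There are at most $\ell^2$ positions for the marks. We fix them, rename them $1$ and $2$, and write $\bn'=(n_3,\dots,n_\ell)$. Call $\bn$ \emph{admissible} if legs $1$ and $2$ are paired with each other, or if both lie in the reduced part of some splitting. Fix $D$ with $(D-s)p>3$, and set
\[
g(\bn',m,E)=\varpi_m\la m^D\sup h(\bn),
\]
where the supremum is over the admissible $\bn$ with the given $\bn'$, $m$ and $E$. We put $g=0$ if there is none.

By Lemma \ref{three}, the data $(\bn',m,E)$ allow at most two values of $k(\bn)$. For a given component $n$ they allow at most two tuples, because a marked pair has $n_1=n_2=n$. Consequently (\ref{goal}) follows if we prove that, for all $m$ and all $|E|\le\ell^A$,
\begin{equation}\label{goal2}
\sum_{\bn'}g(\bn',m,E)^p\prod_{i\ge3}\la{n_i}^{-sp}\le C^r\la m.
\end{equation}

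Let $M=\max_{i\ge3}\la{n_i}$. By (\ref{choice}) and H\"older's inequality, the left side of (\ref{goal2}) is at most $\Sigma_1^{1-\vartheta}\Sigma_2^\vartheta$, where
\[
\Sigma_1=\sum_{\bn':\,g\ne0}M^{2\tau}\prod_{i\ge3}\la{n_i}^{-1-3\delta},\qquad
\Sigma_2=\sum_{\bn'}g^\kappa M^{-2\tau}\prod_{i\ge3}u_{n_i}.
\]
Here we used $M^{2\tau(1-2\vartheta)}\ge1$.

\medskip
\noindent\textbf{Step 4. The bound $\Sigma_1\le C^r\la m$.}
At the cost of a factor $\ell$, assume that $\la{n_3}=M$. If leg $3$ is paired with another leg of $\bn'$, these two legs carry the summable weight $M^{-1-4\delta}$. The other legs can be summed freely.

Otherwise fix $n_4,\dots,n_\ell$. If legs $1$ and $2$ are paired, then $m$ determines $n_3$. If they are not, then legs $1,2,3$ all lie in the reduced part. By Lemma \ref{three}, $n_3$ then takes at most $C^r\la m\max_{i\ge4}\la{n_i}^\delta$ values. The weight of leg $3$ is $M^{2\tau-1-3\delta}=M^{-\delta}$, which compensates for this. Summing over $n_4,\dots,n_\ell$ gives the bound.

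\medskip
\noindent\textbf{Step 5. The bound $\Sigma_2\le C^r$.}
Fix a tree and the numbers $m_v,E_v$. Let $\Gamma$ be the sum of $M^{-2\tau}\prod_{i\ge3}u_{n_i}$ over those $\bn'$ that extend to a labeling in $\Z$ with these numbers. We claim that
\begin{equation}\label{Gamma}
\Gamma\le C^r\prod_v\la{m_v}^C\la{E_v}^\nu.
\end{equation}

Assume this for the moment. We have $[Z_r]\le C^r$ and $\varpi_m\la m^D\le\prod_vC\varpi_{m_v}\la{m_v}^D$. Apply Minkowski's inequality in $\ell^\kappa$ to the sum over $T$ and $(m_v)$. Then bound the supremum over $n_1,n_2$ by the sum over all possible values of $(\mathcal E_v)_{v\ne v_0}$. By (\ref{EE}) and (\ref{Gamma}),
\[
\Sigma_2^{1/\kappa}\le C^r\Big(\sum_{m'}|\widehat f(m')|\varpi_{m'}\la{m'}^{D+C}\Big)^r\Big(\la E^{2\nu}\Big(\sum_{e\in\Z}\la e^{-\gamma\kappa+2\nu}\Big)^{r-1}\Big)^{1/\kappa}.
\]
This is at most $C^r$, by (\ref{f}), $\gamma\kappa>1$ and $|E|\le\ell^A$.

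We now prove (\ref{Gamma}). Applying Lemma \ref{vertex} from the leaves inward gives the following \emph{branch estimate}. For a branch hanging from a line with label $j$, the sum over its labelings of the product of the weights $u$ of its leaves is at most $u_j\prod C\la{m_v}^{\tau+1}\la{E_v}^\nu$. The product is over the vertices of the branch.

Call the path from leaf $1$ to leaf $2$ the \emph{spine}. Put $B=2\ell\prod_v\la{m_v}$. By conservation of momentum, every label $j$ off the spine has $\la j\le BM$, and every label $j$ on the spine has $\big||j|-|n_1|\big|\le BM$. We distinguish two cases.

\smallskip
\textbf{Case 1.} \emph{The tuple $\bn'$ extends to a labeling with $|n_1|\le4BM$.} Then $M^{-2\tau}\le CB^{2\tau}u_{n_1}u_{n_2}$. Hang the whole tree from leaf $1$ and use the branch estimate. What remains is $\sum u_{n_1}^2<\infty$. So these $\bn'$ satisfy (\ref{Gamma}).

\smallskip
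\textbf{Case 2.} \emph{It does not.} Take any extension. All its spine labels have modulus greater than $3BM$ and comparable to $|n_1|$. Suppose that the two spine legs were paired at every vertex of the spine. Then all spine labels would be equal. Replacing them by $0$ would change no $m_v$ or $E_v$, and we would be in Case 1.

So at some vertex $v$ the spine legs $j_1,j_2$ are not paired. Let $j_3,\dots,j_6$ be the other legs at $v$, with $|j_3|$ the largest. Since $\la{j_3}\le BM$, there is no pair among $j_1,j_2,j_3$, and
\[
M^{-2\tau}\le CB^{2\tau}u_{j_3}^2\,\frac{u_{n_1}u_{n_2}}{u_{j_1}u_{j_2}}.
\]
Apply the branch estimate to the six branches at $v$. What remains is $\sum u_{j_3}^3u_{j_4}u_{j_5}u_{j_6}$, taken over such legs with the given $m_v$ and $E_v$. For fixed $j_4,j_5,j_6$, Lemma \ref{three} allows at most $C(\la{m_v}\la{E_v}\la{j_4}\la{j_5}\la{j_6})^\nu$ triples $(j_1,j_2,j_3)$. Also $u_{j_3}^3\le u_{j_4}u_{j_5}u_{j_6}$. Since $2\tau>1$, the sum is at most $C(\la{m_v}\la{E_v})^\nu$. Summing over the choices of $v$ and of the leg $j_3$ proves (\ref{Gamma}), and with it the proposition.\qed

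\end{document}
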